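\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}

\begin{document}

\title[Nonlocal equations in star-shaped domains]{Nonlocal equations in star-shaped domains: nonexistence and its failure at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Pohozaev's nonexistence theorem is false for the fractional Laplacian at the critical exponent. For every $s\in(0,1)$ and $n\geq1+2s$ there is a bounded star-shaped domain $\Omega\subset\R^n$ in which
\[(-\Delta)^su=|u|^{\frac{4s}{n-2s}}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega\]
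has a continuous sign-changing solution of finite energy. In contrast, there are no nontrivial bounded solutions in an interval, and no radial ones in a ball.

We also remove the regularity assumptions, on the solution and on the kernel, from the nonexistence theorem of Ros-Oton and Serra for symmetric L\'evy operators. The kernel only has to be nonintegrable, and this condition is necessary.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper studies which nonlinearities rule out nontrivial solutions of
\begin{equation}\label{pb}
\left\{\begin{array}{rcll}Lu&=&f(x,u)&\text{in }\Omega\\ u&=&0&\text{in }\R^n\setminus\Omega\end{array}\right.
\end{equation}
when the bounded domain $\Omega$ is star-shaped with respect to the origin. The operator is
\[Lu(x)={\rm PV}\int_{\R^n}\bigl(u(x)-u(x+y)\bigr)K(y)\,dy,\]
where $K\geq0$ is even, $\int\min(1,|y|^2)K<\infty$, and, for some $\sigma\in(0,2)$,
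\begin{equation}\label{mono}
r\mapsto r^{n+\sigma}K(r\theta)\quad\text{is nondecreasing for each }\theta\in S^{n-1}.
\end{equation}
We take $f\in C^{0,1}_{\rm loc}(\overline\Omega\times\R)$, with $F(x,t)=\int_0^tf(x,t')\,dt'$ differentiable in $x$, and set
\[\gamma=\frac{n-\sigma}2,\qquad \Psi(x,t)=\gamma\,tf(x,t)-nF(x,t)-x\cdot F_x(x,t).\]
The nonlinearity is \emph{supercritical} if $\Psi>0$ for $t\neq0$. The energy is
\[\|u\|^2=(u,u)=\frac12\iint\bigl(u(x)-u(x+y)\bigr)^2K(y)\,dx\,dy.\]
Consider the space of $L^2$ functions of finite energy that vanish a.e.\ outside $\Omega$. A \emph{bounded solution} is a bounded $u$ in this space such that $(u,\varphi)=\int_\Omega f(x,u)\varphi$ for every $\varphi$ in it.

For the Laplacian, Pohozaev's identity \cite{P} excludes nontrivial solutions for supercritical powers. Together with unique continuation, it excludes them for the critical power too. For $(-\Delta)^s$, Fall and Weth \cite{FW} excluded positive solutions in both cases, and the identity of Ros-Oton and Serra \cite{RS-Poh} excludes all nontrivial bounded solutions in the supercritical case. This identity has been extended to anisotropic operators \cite{RSV}, to general vector fields \cite{DFW}, and to the fractional $p$-Laplacian \cite{O}.

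Kernels satisfying \eqref{mono} were treated by Ros-Oton and Serra in \cite[Theorem 1.1]{RS}. They assume that $K$ is $C^1$ with $|\nabla K|\leq CK/|y|$, and that $u\in W^{1,r}$ for some $r>1$. They verify the last condition in convex domains under further hypotheses on $K$. Our first result needs none of this.

\begin{thm}\label{th1}
Let $K$ be as above, with $\int_{\R^n}K=\infty$. Let $\Omega$ be a bounded star-shaped domain and $u$ a bounded solution of \eqref{pb}. Then $u\equiv0$ in each of the following cases:
\begin{itemize}
\item[(a)] $f$ is supercritical.
\item[(b)] $\Psi\geq0$, and $K$ is not a.e.\ equal to a homogeneous function of degree $-n-\sigma$.
\end{itemize}
\end{thm}

The condition $\int K=\infty$ cannot be dropped; see Section \ref{examples}.

What remains is the scale invariant case, whose model is
\begin{equation}\label{crit}
\left\{\begin{array}{rcll}(-\Delta)^su&=&|u|^{p-1}u&\text{in }\Omega\\ u&=&0&\text{in }\R^n\setminus\Omega,\end{array}\right.\qquad p=\frac{n+2s}{n-2s}.
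\end{equation}
Nonexistence of sign-changing solutions of \eqref{crit} in star-shaped domains is stated as an open problem in \cite{RS}. It is discussed again by Mosconi, Shioji and Squassina \cite{MSS}, who find positive solutions in some contractible domains. Our main result answers the question in the negative.

\begin{thm}\label{th2}
Let $n\geq3$ and $s\in(0,1)$, or $n=2$ and $s\in(0,\frac12]$. Then there is a bounded domain $\Omega\subset\R^n$, star-shaped with respect to an interior point, in which \eqref{crit} has a sign-changing bounded solution $u\in H^s(\R^n)\cap C(\R^n)$.
\end{thm}

In particular, the assumption on $K$ in Theorem \ref{th1} (b) cannot be removed either. In dimension one the answer is the opposite, and the same is true for radial solutions.

\begin{thm}\label{th3}
Let $s\in(0,1)$, $n>2s$, and let $u$ be a bounded solution of \eqref{crit}. Then $u\equiv0$ in each of the following cases:
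\begin{itemize}
\item[(a)] $n=1$ and $\Omega$ is a bounded interval.
\item[(b)] $n\geq2$, $\Omega$ is a ball, and $u$ is radial.
\end{itemize}
\end{thm}

Theorems \ref{th1} and \ref{th3} start from an estimate for the dilations
\[T_\tau u(x)=e^{\gamma\tau}u(e^\tau x).\]

\begin{prop}\label{prop}
Let $K$, $\Omega$ and $u$ be as in Theorem \ref{th1}, and assume $\Psi\geq0$. Then $\Psi(x,u)=0$ a.e.\ in $\Omega$, and for $0<\tau\leq1$
\[\|T_\tau u-u\|^2\leq C\tau^2,\qquad 0\leq\|u\|^2-\|T_\tau u\|^2\leq C\tau^2.\]
\end{prop}

The use of $T_\tau u$ as a test function comes from \cite{RS-Poh,RS}. We keep the term $\|T_\tau u-u\|^2$, which is discarded there, and it takes the place of regularity. Perera and Sportelli \cite{PS} have recently used scaling and convexity defects to avoid regularity assumptions for weighted equations in $\R^n$.

\begin{rem}
The boundary of the domain in Theorem \ref{th2} contains pieces of cones with vertex at the origin. So the domain is not strictly star-shaped, and we do not claim that it is smooth. We do not know whether \eqref{crit} can have nontrivial solutions in smooth strictly star-shaped domains, for instance nonradial ones in a ball. The case $n=2$, $s>\frac12$ is also left open.
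\end{rem}

Section \ref{examples} contains some examples, and Section \ref{sketch} outlines the construction behind Theorem \ref{th2}. Proposition \ref{prop} and Theorem \ref{th1} are proved in Section \ref{sec4}, and Theorem \ref{th3} in Section \ref{sec5}. Sections \ref{sec6} and \ref{sec7}, which do not depend on those two, contain the proof of Theorem \ref{th2}.

\section{Examples}\label{examples}

\begin{itemize}
\item[(i)] Theorem \ref{th1} (a) covers $K(y)=a(y/|y|)|y|^{-n-\sigma}$ for every even, nonnegative, nonzero $a\in L^1(S^{n-1})$, in every bounded star-shaped domain.

\item[(ii)] The kernel $K(y)=\min(|y|^{-n},|y|^{-n-\sigma})$ defines an operator of order zero. If $n>\sigma$, Theorem \ref{th1} (b) applies to it with $f=|u|^{q-1}u$ for all $q\geq\frac{n+\sigma}{n-\sigma}$.

\item[(iii)] Let $m=\int K\in(0,\infty)$, $q>1$ and $\Omega=B_r$. The equation $Lu=u^q$ reads $u^q-mu=-K*u$. The function $t^q-mt$ has a simple positive zero, and convolution with $K$ has norm at most $\int_{B_{2r}}K$ on $L^\infty(B_r)$. For small $r$, the contraction principle gives a positive bounded solution. Thus nonexistence fails for every power and every such kernel. These solutions jump across $\partial\Omega$, so they are not in $W^{1,1}(\R^n)$.
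\end{itemize}

\section{Sketch of the proof}\label{sketch}

We describe informally the proof of Theorem \ref{th2}. By the identity of \cite{RS-Poh}, the quotient $u/{\rm dist}(\cdot,\partial\Omega)^s$ has to vanish wherever $x\cdot\nu>0$. This is the free boundary condition of the fractional obstacle problem \cite{S}. We therefore let $\partial\Omega$ consist of free boundaries and pieces of cones.

The solution is a sum of concentrated bubbles of both signs. Away from their centers they act as point charges, with potential $V=\sum a_y|x-y|^{2s-n}$. We choose the charges so that both $V$ and its Kelvin transform are close to a multiple of $|x|^2-\rho^2$ near the origin. This is impossible for $s=1$, when $V$ is harmonic. The constraint $u\geq0$ near infinity then makes $u$ compactly supported.

As in the classical theory \cite{BLR}, each bubble must satisfy $n+1$ balancing conditions. The radial one is met by adjusting the charges. For the other $n$, we remove from the domain $n$ thin cones that pass close to the bubble, and adjust their apertures. The effect of a cone can be made arbitrarily small because rays have zero capacity, and this is where $n\geq1+2s$ is needed. A second obstacle condition stops the cones near $|x|=\rho$, so that the origin stays in $\Omega$.

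Finally, a comparison between the solution and its dilations shows that $\Omega$ is star-shaped. No regularity theory for the free boundary is used.

\section{Proof of Proposition \ref{prop} and Theorem \ref{th1}}\label{sec4}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $\varphi=T_\tau u-u$ and $g(y)=|y|^{n+\sigma}K(y)$. Changing variables,
\begin{equation}\label{defect}
\Delta_\tau:=\|u\|^2-\|T_\tau u\|^2=\frac12\int\|u-u(\cdot+y)\|_{L^2}^2\,\frac{g(y)-g(e^{-\tau}y)}{|y|^{n+\sigma}}\,dy\geq0.
\end{equation}
Since $\Omega$ is star-shaped, $T_\tau u$ vanishes outside $\Omega$, and
\[\Pi_\tau:=\int_\Omega\bigl\{F(x,T_\tau u)-F(x,u)\bigr\}=\int_\Omega\bigl\{e^{-n\tau}F(e^{-\tau}x,e^{\gamma\tau}u)-F(x,u)\bigr\}.\]
The $\tau$-derivative of the last integrand is $e^{-n\tau}\Psi(e^{-\tau}x,e^{\gamma\tau}u)$, which is bounded and nonnegative. Hence $\Pi_\tau\geq0$, and $\Pi_\tau/\tau\to\int_\Omega\Psi(x,u)$ as $\tau\to0$.

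Testing the equation with $\varphi$ gives $\|\varphi\|^2+\Delta_\tau=-2\int f(x,u)\varphi$. Since $f$ is locally Lipschitz, $\Pi_\tau\leq\int f(x,u)\varphi+M\|\varphi\|_{L^2}^2$ for some $M$. Therefore
\[\tfrac12\|\varphi\|^2+\tfrac12\Delta_\tau+\Pi_\tau\leq M\|\varphi\|_{L^2}^2.\]
The symbol of $L$ is $\int(1-\cos\xi\cdot y)K(y)\,dy$. By the Riemann--Lebesgue lemma, its lower limit at infinity is at least $\int_{|y|>r}K$ for every $r>0$. So the symbol exceeds $4M$ outside some ball. Inside that ball $|\hat\varphi|\leq C\tau$, because $\hat u$ is smooth. Thus $M\|\varphi\|_{L^2}^2\leq\frac14\|\varphi\|^2+C\tau^2$, and
\[\tfrac14\|\varphi\|^2+\tfrac12\Delta_\tau+\Pi_\tau\leq C\tau^2.\]
The three terms on the left are nonnegative, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Part (a) follows from $\Psi(x,u)=0$. For (b), suppose $u\not\equiv0$. Then $\|u-u(\cdot+y)\|_{L^2}$ is continuous in $y$ and positive for $y\neq0$. The function $\bar g(r)=\int_{S^{n-1}}g(r\theta)\,d\theta$ is finite and nondecreasing. For $0<a<b$, \eqref{defect} and Proposition \ref{prop} give
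\[\tau\bigl(\bar g(e^{-\tau}b)-\bar g(a)\bigr)\leq\int_a^b\bigl(\bar g(r)-\bar g(e^{-\tau}r)\bigr)\frac{dr}r\leq C\tau^2.\]
So $\bar g$ is constant. By \eqref{mono}, $g$ is constant on almost every ray, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec5}

In the rest of the paper $\sigma=2s$, $\beta=2\gamma=n-2s$ and $f(t)=|t|^{p-1}t$. Note that $\gamma tf(t)=nF(t)$.

An interval or a ball is star-shaped with respect to each of its points $x_0$. Proposition \ref{prop} gives $(x-x_0)\cdot\nabla u\in H^s(\R^n)$ for all of them. Hence
\[u\in H^{1+s}(\R^n),\qquad \mu:=(-\Delta)^su\in H^{1-s}(\R^n).\]

\begin{proof}[Proof of Theorem \ref{th3} (a)]
Let $\Omega=(0,1)$. Since $s<\frac12$, the function $\mu$ is continuous, and $\mu(0)=f(u(0))=0$. By the Sobolev embedding and the density of smooth functions,
\begin{equation}\label{small}
|u(x)|\leq C|x|^{\frac12+s},\qquad\mu(-z)=o(z^{\frac12-s})\quad\text{as }z\downarrow0.
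\end{equation}
For $z>0$ let $X(x)=-1/(x+z)$. Then
\[\int\mu\,(Xu'+\gamma X'u)=\int\bigl(XF(u)\bigr)'=0.\]
The kernel of $(-\Delta)^s$ is an even distribution $k$ with $tk'(t)=-(1+2s)k(t)$. For $\varphi\in C_c^\infty(-z,\infty)$, integration by parts and symmetrization give
\[\int(-\Delta)^s\varphi\,(X\varphi'+\gamma X'\varphi)=-\frac{1+2s}2\iint\varphi(x)\varphi(y)k(x-y)B(x,y)\,dx\,dy,\]
where
\[B(x,y)=\frac{X'(x)+X'(y)}2-\frac{X(x)-X(y)}{x-y}=\frac{(x-y)^2}{2(x+z)^2(y+z)^2}.\]
Here $t^2k(t)$ is a nonzero multiple of $|t|^\beta$. Approximating $u$ in $H^1$, we obtain
\[\iint\frac{u(x)u(y)|x-y|^\beta}{(x+z)^2(y+z)^2}\,dx\,dy=0.\]

Let $m_z$ be the image of the measure $u(x)(x+z)^{-1-2s}dx$ under $x\mapsto\xi=1/(x+z)$. The last identity says that $\iint|\xi-\eta|^\beta dm_z\,dm_z=0$. Also, $m_z(\R)$ is a constant multiple of $\mu(-z)$. Therefore, for some $c>0$,
\begin{align*}
c\int_\R\Bigl|\int(e^{it\xi}-1)\,dm_z(\xi)\Bigr|^2\frac{dt}{|t|^{1+\beta}}&=\iint\bigl(\xi^\beta+\eta^\beta-|\xi-\eta|^\beta\bigr)\,dm_z\,dm_z\\
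&=2m_z(\R)\int_0^1\frac{u(x)}{(x+z)^2}\,dx.
\end{align*}
By \eqref{small}, the right hand side is $o(z^{1/2-s})\,O(z^{s-1/2})=o(1)$. Moreover $u\,x^{-1-2s}$ is integrable, so $m_0$ is a finite measure on $[1,\infty)$ and $\hat m_z\to\hat m_0$ pointwise. By Fatou's lemma, $\hat m_0$ is constant. Hence $m_0=0$ and $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} (b)]
Let $\Omega=B_1$. For $|x|=e^t$, put $w(t)=|x|^\gamma u(x)$ and $h(t)=|x|^{\gamma+2s}\mu(x)$. Then $h=f(w)$ for $t<0$ and $w=0$ for $t\geq0$. As $\mu=O(|x|^{-n-2s})$ at infinity, $w$, $w'$ and $h$ belong to $L^2(e^{nt}dt)$. Thus
\begin{equation}\label{rad}
\int e^{nt}h\,(w'+\gamma w)\,dt=\int\bigl(e^{nt}F(w)\bigr)'dt=0.
\end{equation}
The classical formula for powers gives $(-\Delta)^s|x|^{s+i\xi}=m(\xi)|x|^{-s+i\xi}$, with
\[m(\xi)=4^s\,\frac{\Gamma(\frac{n+s+i\xi}2)\,\Gamma(\frac{s-i\xi}2)}{\Gamma(\frac{n-s+i\xi}2)\,\Gamma(\frac{-s-i\xi}2)}.\]
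Let $W(\xi)=\int e^{(n/2+i\xi)t}w\,dt$. Testing this formula with $u$ shows that the same transform of $h$ is $mW$. That of $w'+\gamma w$ is $-(s+i\xi)W$. By Plancherel's theorem, \eqref{rad} becomes
\[\int_\R(s-i\xi)\,m(\xi)\,|W(\xi)|^2d\xi=0.\]
Now $(s-i\xi)m=-4^s(s+i\xi)G_n\overline{G_2}$, where $G_j=\Gamma(\frac{j+s+i\xi}2)/\Gamma(\frac{j-s+i\xi}2)$. We have
\[\arg G_j=\int_{(j-s)/2}^{(j+s)/2}\ \sum_{k\geq0}\frac{\xi/2}{(a+k)^2+\xi^2/4}\,da.\]
For $\xi\geq0$ the sum is nonincreasing in $a$, and it equals $\frac\pi2\tanh\frac{\pi\xi}2$ at $a=\frac12$. Hence $0\leq\arg G_n\leq\arg G_2\leq s\pi/2$. Since $0\leq\arg(s+i\xi)<\pi/2$, the real part of $(s-i\xi)m$ is negative. By conjugation this also holds for $\xi<0$. Thus $W\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{th2}: the limit problem}\label{sec6}

From now on $\beta\geq1$. Multiplying $u$ by a constant, we replace $(-\Delta)^s$ by its multiple $L$ whose inverse is $I\mu=|x|^{-\beta}*\mu$. We work in $\dot H^s(\R^n)$, with $(u,v)=\int vLu$, and ``harmonic'' refers to $L$. A \emph{supersolution} is a function $S\in\dot H^s$ with $LS\geq0$ in $\R^n$; it is nonnegative. We write
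\[\Phi_y=|x-y|^{-\beta},\qquad D=x\cdot\nabla+\gamma,\qquad u^*(x)=|x|^{-\beta}u(x/|x|^2).\]
The maps $T_\tau$ and $u\mapsto u^*$ are isometries that preserve supersolutions. The bubble $U=U(0)(1+|x|^2)^{-\gamma}$ is normalized by $LU=U^p$. Then $U^*=U$, $\int U^p=U(0)$, and the value of $L(u^*)/U^p$ at $x$ is that of $Lu/U^p$ at $x/|x|^2$. Note also that
\begin{equation}\label{C2}
|L\varphi|\leq C\|\varphi\|_{C^2}U^p\qquad\text{for }\varphi\in C^2_c(B_5).
\end{equation}

We use the following facts of Riesz potential theory \cite{L}. Let $\Sigma$ be closed, and let $\phi$ be $U$, or $\Phi_y$ with $y\notin\Sigma$, or $1$ if $\Sigma$ is compact. Let $\cR_\Sigma\phi$ be the function of least norm that is $\geq\phi$ a.e.\ on $\Sigma$. It is the smallest supersolution with this property, it is $\leq\phi$, and it equals $I\omega$ for a measure $\omega\geq0$ on $\Sigma$. Its energy $\int\phi\,d\omega$ is monotone and countably subadditive in $\Sigma$. On finite unions of solid circular cones, possibly truncated, a.e.\ inequalities in $\dot H^s$ hold quasi-everywhere. For such compact sets ${\rm cap}\,\Sigma=\|\cR_\Sigma1\|^2$, and $\mu(\Sigma)\leq{\rm cap}\,\Sigma\cdot\sup_\Sigma I\mu$ for every measure $\mu\geq0$. Rays have zero capacity, since $\beta\geq1$.

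We will choose first $\rho$ small, and then $\delta$ small depending on $\rho$. In this section $c$ and $C$ depend only on $n$ and $s$, while $M$ may also depend on $\rho$.

The first lemma places the charges. Let $G$ be the group of signed permutations of the coordinates. Given points $y_1,y_2,y_3$ and numbers $q_1$, $q_2=-1$, $q_3$, we set $Y=\bigcup_lGy_l$ and
\[a_y=\frac{q_l|y_l|^\gamma}{|G|}\ \text{ for }y\in Gy_l,\qquad V=\sum_{y\in Y}a_y\Phi_y,\qquad V_y=V-a_y\Phi_y.\]

\begin{lem}\label{charges}
There is $\kappa>0$ and, for a sequence $\rho\to0$, there are points $y_l$ and numbers $q_1^0,q_3^0>0$ such that the following holds whenever $|q_l-q_l^0|\leq\rho^{2+\gamma}$ for $l=1,3$.
\begin{itemize}
\item[(a)] The $3|G|$ points $gy_l$ lie on distinct rays, and $c\leq|y|,|a_y|\leq C$ on $Y$.
\item[(b)] $V(\rho x)/(\kappa\rho^2)$ and $V^*(\rho x)/(\kappa\rho^2)$ tend to $|x|^2-1$ in $C^3(B_6)$.
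\item[(c)] $V_y(y)/a_y\geq2$ for all $y\in Y$.
\item[(d)] $DV_{y_1}(y_1)=c_1(q_3-q_3^0)$ and $DV_{y_3}(y_3)=-c_3(q_1-q_1^0)$, with $c_1,c_3\geq c$.
\end{itemize}
\end{lem}

\begin{proof}
We take $y_l=e^{(l-2)d}\theta_l$, with $d>0$ and $|\theta_l|=1$. For $x=e^t\theta$ we have $|x|^\gamma V(x)=\sum_lq_l\,k(t-(l-2)d;\theta,\theta_l)$, where
\[k(t;\theta,\theta')=\frac1{|G|}\sum_{g\in G}(2\cosh t-2\theta\cdot g\theta')^{-\gamma}.\]
Let $b=-\partial_tk$, which is odd in $t$ and positive for $t>0$. Charges on the sphere through $y$ do not contribute to $DV_y(y)$. So the formulas in (d) hold with
\[q_1^0=\frac{b(d;\theta_2,\theta_3)}{b(2d;\theta_1,\theta_3)},\qquad q_3^0=\frac{b(d;\theta_1,\theta_2)}{b(2d;\theta_1,\theta_3)},\qquad c_l=\frac{b(2d;\theta_1,\theta_3)}{|y_l|^\gamma}.\]

Consider first the directions $\bar\theta_1=\bar\theta_3=(1,0,\dots,0)$ and $\bar\theta_2=(1,\dots,1)/\sqrt n$, for which $q_1^0=q_3^0=:q(d)$. Let $q_1=q_3=q(d)$. By symmetry and $\Delta|x|^{-\beta}=2\beta(1-s)|x|^{-\beta-2}$,
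\[V=V^*=m_0(d)+\frac{\beta(1-s)}n\,m_2(d)|x|^2+O(|x|^4),\]
where $m_j(d)=2q(d)\cosh((\gamma+j)d)-1$. As $d\to0$, the numerator of $q$ tends to zero and its denominator to infinity. As $d\to\infty$, $q(d)\sim e^{\gamma d}$. So $m_0$ has a first zero $d_0$, is negative before it, and $m_2(d_0)>0$. Let $\kappa=\beta(1-s)m_2(d_0)/n$. For $d\uparrow d_0$, define $\rho$ by $m_0(d)=-\kappa\rho^2$.

Now choose $\theta_l$ with $|\theta_l-\bar\theta_l|\leq\rho^3$ and with all the $g\theta_l$ distinct. This, and the allowed change in $q_l$, alters each derivative of $V$ and $V^*$ near the origin by $o(\rho^2)$. So (a), (b) and (d) hold. Each $\bar\theta_l$ has a nontrivial stabilizer, so each $y$ has a point of its own orbit within distance $C\rho^3$. Its own orbit therefore contributes at least $c\rho^{-3\beta}$ to $V_y(y)/a_y$. The other orbits contribute $O(1)$, and (c) follows.
\end{proof}

We next define the cones and the obstacle problem. Let $\zeta_{l,1},\dots,\zeta_{l,n}$ be unit vectors orthogonal to $\theta_l$, with mutual scalar products $-1/(n-1)$. They span $\theta_l^\perp$ and their sum is zero. For apertures $r_{l,k}\in[0,\delta/(4n)]$, let
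\[\cC_{y_l}=\bigcup_{k:\,r_{l,k}>0}\bigl\{t\theta:\ t\geq0,\ |\theta|=1,\ |\theta-\theta_l\cos\delta-\zeta_{l,k}\sin\delta|\leq r_{l,k}\bigr\}.\]
Put $\cC_{gy_l}=g\cC_{y_l}$ and $\cC=\bigcup_y\cC_y$. For small $\delta$, all these cones meet only at the origin. Let
\begin{gather*}
A=(\cC\setminus B_{2\rho})\cup\{|x|\geq1/(2\rho)\},\\
\cK=\{w\in\dot H^s:\ w\geq0\text{ a.e.\ on }A,\ \ w\leq0\text{ a.e.\ on }\cC\}.
\end{gather*}
Suppose that $v$ agrees on $A\cup\cC$ with a function in $\dot H^s$. We denote by $Z(v)$ the function $z\in\dot H^s$ of least norm such that $v+z\geq0$ on $A$ and $v+z\leq0$ on $\cC$. It is harmonic outside $A\cup\cC$. If $v\in\dot H^s$, then $v+Z(v)$ is the projection of $v$ onto $\cK$. Finally, let
\[W_y=\cR_{\cC_y}\Phi_y=I\omega_y,\qquad h_y=W_y(y)=\|W_y\|^2.\]

\begin{lem}\label{comp}
Let $S$ be a supersolution.
\begin{itemize}
\item[(a)] If $v'-v\leq S$ on $A\cup\cC$, then $Z(v)-Z(v')\leq S$.
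\item[(b)] If $-v\leq S$ on $A$, then $Z(v)\leq S$. If $v\leq S$ on $\cC$, then $Z(v)\geq-S$.
\item[(c)] $Z(v)$ depends continuously on $v\in\dot H^s$ and on the apertures. Also $h_y$ is continuous in the apertures.
\end{itemize}
Parts (a) and (b) hold for any pair of closed sets in place of $A$ and $\cC$.
\end{lem}

\begin{proof}
For (a), let $\varphi=(Z(v)-Z(v')-S)_+$. Then $Z(v)-\varphi$ is admissible for $v$, and $Z(v')+\varphi$ is admissible for $v'$. So $(Z(v),\varphi)\leq0\leq(Z(v'),\varphi)$, and
\[\|\varphi\|^2\leq(Z(v)-Z(v')-S,\varphi)\leq0.\]
For (b), argue in the same way with $\varphi=(\pm Z(v)-S)_+$.

For (c), let the apertures converge, and let $\cK_j$ and $\cK$ be the corresponding sets. The projections converge strongly if weak limit points of sequences $w_j\in\cK_j$ lie in $\cK$, and each $w\in\cK$ is the strong limit of such a sequence \cite{M}. The first property follows from a.e.\ convergence.

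For the second, we may assume that $w$ has compact support away from the origin and from the axes of the cones whose aperture tends to zero. Indeed, this set has zero capacity, so there are functions $\varphi_i\geq0$ with such support converging to $|w|$. Then $\max(-\varphi_i,\min(w,\varphi_i))$ lies in $\cK$ and converges to $w$. Now take $w_j(x)=w(|x|\,\Xi_j(x/|x|))$, where the diffeomorphisms $\Xi_j$ of the sphere tend smoothly to the identity and match the remaining cones. The same argument with both sets equal to $\cC_y$ applies to $W_y$.
\end{proof}

\begin{lem}\label{cones}
Let $y=y_l$, and let $\delta$ be small.
\begin{itemize}
\item[(a)] If $r_{l,k}=\delta/(4n)$ for some $k$, then $h_y\geq c\delta^{-\beta}$.
\item[(b)] $\|\cR_{\cC_y}U\|^2\leq C\delta^{2\beta-1}h_y$, and $\cR_{\cC_y}U(y)=\int U\,d\omega_y\leq C\delta^{\beta-1/2}h_y$.
\item[(c)] $DW_y(y)=0$. If $r_{l,k}=0$, then $\zeta_{l,k}\cdot\nabla W_y(y)\leq-ch_y/\delta$.
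\end{itemize}
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $\Sigma_j=\cC_y\cap\{e^{j\delta}\leq|x|/|y|\leq e^{(j+1)\delta}\}$. On $\Sigma_0$ we have $W_y=\Phi_y\geq c\delta^{-\beta}$. Hence, by scaling,
\begin{equation}\label{cap}
{\rm cap}\,\Sigma_j=e^{\beta j\delta}\,{\rm cap}\,\Sigma_0\leq Ce^{\beta j\delta}\delta^{2\beta}h_y.
\end{equation}
In case (a), $\Sigma_0$ contains a ball of radius $c\delta$, and the claim follows. The first bound in (b) follows from \eqref{cap} and $\|\cR_{\cC_y}U\|^2\leq\sum_j{\rm cap}\,\Sigma_j\cdot\sup_{\Sigma_j}U^2$. The other two quantities in (b) both equal $(\cR_{\cC_y}U,W_y)$, to which we apply the Cauchy--Schwarz inequality.

The inversion in the sphere $|x|=|y|$ preserves $\cC_y$, and its Kelvin transform fixes $\Phi_y$. So it fixes $W_y$, and $DW_y(y)=0$. Next, $\omega_y(\Sigma_j)\leq{\rm cap}\,\Sigma_j\cdot\sup_{\Sigma_j}\Phi_y$, and $\sup_{\Sigma_j}\Phi_y\leq Ce^{-\gamma j\delta}(|j|\delta)^{-\beta}$ for $|j|\geq2$. Thus
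\[\int_{\Sigma_j}\Phi_y\,d\omega_y\leq C|j|^{-2\beta}h_y\qquad\text{for }|j|\geq2.\]
So at least half of $h_y=\int\Phi_y\,d\omega_y$ comes from a ball $B_{C\delta}(y)$. If $r_{l,k}=0$, then $\zeta_{l,k}\cdot z\leq-\delta|z|/(2n)$ on $\cC_y$. Therefore
\[\zeta_{l,k}\cdot\nabla W_y(y)=\beta\int\frac{\zeta_{l,k}\cdot z}{|z-y|^2}\,\Phi_y(z)\,d\omega_y(z)\leq-\frac{ch_y}\delta.\qedhere\]
\end{proof}

We can now fix the range of the parameters. Let $\bar h=1+\max V_y(y)/a_y$, the maximum being over $y\in Y$ and the allowed $q_1,q_3$. By Lemmas \ref{comp} (c) and \ref{cones} (a), there is $\bar r_l\in(0,\delta/(4n))$ such that a single cone of aperture $\bar r_l$ gives $h_{y_l}=\bar h$. We set
\[r_{l,k}=\frac{t_l\,\xi_{l,k}}{\max_j\xi_{l,j}},\qquad0\leq t_l\leq\bar r_l,\quad\xi_{l,k}\geq0,\quad\sum_k\xi_{l,k}=1.\]
The parameters $q_1,q_3,t_l,\xi_{l,k}$ range over a compact convex set $\mathcal P$. All estimates below are uniform on $\mathcal P$. By subadditivity $h_y\leq n\bar h$. So, with $P=\cR_\cC U\leq\sum_y\cR_{\cC_y}U$, Lemma \ref{cones} (b) gives
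\begin{equation}\label{thin}
\|P\|+P(y)+\int U\,d\omega_y\longrightarrow0\qquad\text{as }\delta\to0.
\end{equation}
Here we used that, for $y'\neq y$, $\cR_{\cC_{y'}}U$ is harmonic in a ball around $y$ that does not depend on $\delta$.

The function $V$ is large on the cones near $Y$, and we need to subtract this part. Fix $\vartheta\in C_c^\infty(\R^n\setminus\{0\})$, independent of $\rho$, with $0\leq\vartheta\leq1$ and $\vartheta=1$ on an annulus containing a fixed neighborhood of $Y$. Let
\[\tilde V=V-\sum_ya_yI(\vartheta\omega_y).\]
Every admissible $z$ is prescribed on the supports of the measures $\vartheta\omega_y$, so $(z,\tilde V-V)$ is the same for all of them. It follows that
\begin{equation}\label{same}
V+Z(V+E)=\tilde V+Z(\tilde V+E)\qquad\text{for all }E\in\dot H^s.
\end{equation}
By \eqref{thin}, Lemma \ref{charges} (b) also holds for $\tilde V$ if $\delta$ is small enough depending on $\rho$. We write
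\[O=\{|x|\geq1/(3\rho)\},\qquad Q=\rho^2\min(\rho^\beta,|x|^{-\beta}).\]
Then $Q$ is a supersolution, and $A\subset\frac34A\subset\cC\cup O$.

\begin{lem}\label{bounds}
Let $v$ be $\tilde V$ or $\tilde V^*$, and let $0<|\tau|\leq\frac1{10}$. Then $|v|+|T_\tau v-v|/|\tau|$ is at most $CQ$ on $O$, and at most $MU$ on $\cC$.
\end{lem}

\begin{proof}
The bound on $O$ follows from Lemma \ref{charges} (b) after inversion. On $\cC$ it suffices to treat $\tilde V$, and we consider $\cC_y$. The terms with $y'\neq y$ are potentials of compactly supported measures of bounded mass, whose distance to $\cC_y$ is bounded below independently of $\delta$. So they satisfy the bound. The same applies to $\Phi_y-I(\vartheta\omega_y)$ outside a neighborhood of ${\rm supp}\,\vartheta$. In that neighborhood we use that, on $\cC_y$,
\[\Phi_y(x)-I(\vartheta\omega_y)(x)=(1-\vartheta(x))\Phi_y(x)+\int\frac{\vartheta(x)-\vartheta(z)}{|x-z|^\beta}\,d\omega_y(z).\]
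The integral and its gradient are bounded by $CW_y\leq C\Phi_y$ everywhere. In a fixed ball around $y$ they are bounded by $C\int U\,d\omega_y$.
\end{proof}

The next lemma provides the barriers. We write $\psi^\rho(x)=\psi(\rho x)/(\kappa\rho^2)$.

\begin{lem}\label{barrier}
Fix balls $B\Subset B'\subset B_4$, a smooth function $\psi_0$, and $S_0\in\dot H^s$ with $LS_0\geq cU^p$ and $S_0=\psi_0$ in $B'$. Assume that $|\psi|\leq CQ$ on $O$ and $|\psi|\leq MU$ on $\cC$. If $\rho$ and $\|\psi^\rho-\psi_0\|_{C^2(B_5)}$ are small, and then $\delta$ is small, there is $S\in\dot H^s$ such that
\begin{gather*}
LS\geq c_\rho U^p,\qquad S=\psi\ \text{ in }\rho B,\\
S\geq\psi\ \text{ on }\ \cC\cup O\cup\rho\bigl(B_4\cap\{S_0\geq\psi_0\}\bigr),
\end{gather*}
where $c_\rho>0$ does not depend on $\psi$ or $\delta$.
\end{lem}

\begin{proof}
Take cutoff functions $\varphi_1\in C_c^\infty(B_5)$ and $\varphi_2\in C_c^\infty(B')$, equal to $1$ on $B_4$ and on $B$ respectively. Let $S_1=CQ+M\cR_{\cC\setminus\rho B'}U$, and define $S$ by
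\[S^\rho=S_0+\varphi_1(\psi^\rho-\psi_0)+(1-\varphi_2)S_1^\rho.\]
In $B'$ we have $Q^\rho=\rho^\beta/\kappa$. The second term of $S_1$ is harmonic in $\rho B'$, and its norm is at most $M\|P\|\to0$. So $\varphi_2S_1^\rho$ is small in $C^2$, and \eqref{C2} gives $LS^\rho\geq\frac c2U^p$.

Clearly $S^\rho=\psi^\rho$ in $B$, and $S^\rho\geq\psi^\rho$ on $B_4\cap\{S_0\geq\psi_0\}$, which contains $B'$. The sum of the first two terms of $S^\rho$ is a supersolution by \eqref{C2}, hence nonnegative. So $S\geq S_1\geq|\psi|$ on $(\cC\cup O)\setminus\rho B'$.
\end{proof}

\begin{prop}\label{shape}
Let $\rho$, and then $\delta$ and $\eta$, be small. Let $E\in\dot H^s$ satisfy $|LE|\leq\eta U^p$. Let $v$ be $V+E$ or $\tilde V+E$, and $w=v+Z(v)$.
\begin{itemize}
\item[(a)] $w\geq0$ on $\frac34A$, $w=0$ outside some ball, and $w\leq-c\rho^2$ in $B_{\rho/2}$.
\item[(b)] If $|\tau|\leq\frac1{10}$, $S$ is a supersolution, and $|T_\tau v-v|\leq S$ on $\cC\cup O$, then $|T_\tau Z(v)-Z(v)|\leq S$.
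\item[(c)] If also $|L(T_\tau E-E)|\leq\eta|\tau|U^p$ for small $|\tau|$, then for small $\tau>0$
\[w(e^\tau x)\geq e^{2\tau}w(x)\quad\text{and}\quad w^*(e^\tau x)\geq e^{2\tau}w^*(x)\qquad\text{a.e.\ in }B_{3\rho}.\]
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{same}, $w$ is the same for both choices of $v$. In (a) and (c) we use $v=\tilde V+E$. Note that $Z(v)^*$ solves the obstacle problem for $v^*$, with the inverted sets. Let $\Theta=\min(1,CU)$, with $C$ so large that $\Theta=1$ in $B_5$. It is a supersolution. The integral formula for $L$ gives $L\Theta\geq CU^p$ where $\Theta<1$, and $L\Theta\geq c$ elsewhere. So $L\Theta\geq cU^p$. Let $\varphi_1$ be as in the previous proof.

(a) Let $\psi=\tilde V$, $\psi_0=|x|^2-1$, and $\frac32\leq|x_0|\leq3$. For a small fixed $r$, by \eqref{C2}, Lemma \ref{barrier} applies with $B=B_{r/2}(x_0)$, $B'=B_r(x_0)$ and
\[S_0(x)=\psi_0(x_0)\,\Theta\Bigl(\frac{x-x_0}r\Bigr)+\varphi_1\Bigl(\frac{x-x_0}r\Bigr)\bigl(\psi_0(x)-\psi_0(x_0)\bigr).\]
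If $\eta\leq c_\rho$, then $S+E$ is a supersolution which is $\geq v$ on $\cC$. Lemma \ref{comp} (b) gives $w\geq\tilde V-S=0$ in $\rho B$. By a finite covering, $w\geq0$ for $\frac32\rho\leq|x|\leq3\rho$. The same argument applies to $w^*$. Since $w\geq0$ on $A$, we get $w\geq0$ on $\frac34A$.

Next take $\psi=-\tilde V^*$, $\psi_0=1-|x|^2$ and $S_0=\Theta-\varphi_1(x/r)|x|^2$. We have $|L(S_0-\Theta)|\leq Cr^{2-2s}U^p$, $S_0=\psi_0$ in $B_r$, and $S_0\geq\psi_0$ in $B_4$. For a small fixed $r$, Lemmas \ref{barrier} and \ref{comp} (b) give $w^*\leq0$ in $B_{r\rho/2}$. As $w^*\geq0$ there, $w$ vanishes near infinity.

Finally, Lemmas \ref{comp} (b) and \ref{bounds} give $Z(v)\leq CQ+M\cR_{\cC\setminus B_{2\rho}}U+\eta U$. In $B_{\rho/2}$ this is at most $\kappa\rho^2/4$, while $v\leq-\kappa\rho^2/2$.

(b) Let $A_\tau=e^{-|\tau|}A$. Then $A\subset A_\tau\subset\frac34A$ and $e^{-\tau}A\subset A_\tau\subset\frac34e^{-\tau}A$. A minimizer is unchanged by adding constraints that it already satisfies. So, by (a), for any $b>0$ the functions $Z(v)$ and $bT_\tau Z(v)$ solve the obstacle problem with the same sets $A_\tau$ and $\cC$, and with data $v$ and $bT_\tau v$. Now take $b=1$ and apply Lemma \ref{comp} (a).

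(c) Let $\partial_\tau v(x)=(e^{-2\tau}v(e^\tau x)-v(x))/(1-e^{-2\tau})$, so that $\partial_\tau(|x|^2-1)=1$. Lemma \ref{barrier} applies, uniformly in $\tau\in(0,\frac1{10}]$, with $\psi=\partial_\tau\tilde V$, $\psi_0=1$, $S_0=\Theta$, $B=B_3$ and $B'=B_4$. For small $\eta$ and $\tau$, $S+\partial_\tau E$ is a supersolution, and it is $\geq\partial_\tau v$ on $\cC\cup O\cup B_{4\rho}$. By the proof of (b) and Lemma \ref{comp} (a), $\partial_\tau Z(v)\geq-S-\partial_\tau E$. Hence $\partial_\tau w\geq\psi-S=0$ in $B_{3\rho}$. The proof for $w^*$ is the same.
\end{proof}

The balancing conditions will involve the regular part
\[R_y=V_y+Z(V),\]
which is harmonic near $y$. We end this section by finding their signs on the boundary of $\mathcal P$.

\begin{prop}\label{signs}
Let $\rho$, and then $\delta$, be small. The following inequalities hold with a positive margin that is uniform on $\mathcal P$. In (a) and (b), $y=y_l$.
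\begin{itemize}
\item[(a)] $R_y(y)/a_y>0$ if $t_l=0$, and $R_y(y)/a_y<0$ if $t_l=\bar r_l$.
\item[(b)] $\zeta_{l,k}\cdot\nabla R_y(y)/a_y>0$ if $\xi_{l,k}=0$ and $R_y(y)/a_y\leq\frac12$.
\item[(c)] $\pm DR_{y_1}(y_1)>0$ if $q_3=q_3^0\pm\rho^{2+\gamma}$, and $\mp DR_{y_3}(y_3)>0$ if $q_1=q_1^0\pm\rho^{2+\gamma}$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{same}, $R_y=V_y-a_yW_y+N_y$, where
\[N_y=Z(\tilde V)+a_yI((1-\vartheta)\omega_y)-\sum_{y'\neq y}a_{y'}I(\vartheta\omega_{y'}).\]
By \eqref{thin}, the last two terms tend to zero in $C^1$ near $y$ as $\delta\to0$. Let $S=CQ+MP$, so that $S(y)\leq C\rho^{2+\beta}$ for small $\delta$. Lemmas \ref{comp} and \ref{bounds} and Proposition \ref{shape} (b) give
\[|Z(\tilde V)|\leq S,\qquad|DZ(\tilde V)(y)|\leq S(y).\]
Moreover, $Z(\tilde V)$ is harmonic in $B_{c\delta}(y)$. Differentiating the Poisson formula at the center bounds $\delta|\nabla Z(\tilde V)(y)|$ by a constant times the Poisson integral of $S$, which is at most $S(y)$. Altogether,
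\[|N_y(y)|+|DN_y(y)|+\delta|\nabla N_y(y)|\leq C\rho^{2+\beta}.\]

We have $h_y=0$ if $t_l=0$, and $h_y\geq\bar h$ if $t_l=\bar r_l$. Since $2\leq V_y(y)/a_y\leq\bar h-1$, this gives (a). In case (b) we have $h_y\geq1$, and Lemma \ref{cones} (c) gives the lower bound $(c-C\rho^{2+\beta})/\delta-M$. Part (c) follows from Lemma \ref{charges} (d), since $DW_y(y)=0$ and $\beta>\gamma$.
\end{proof}

\section{Proof of Theorem \ref{th2}: the nonlinear problem}\label{sec7}

We now fix $\rho$, $\delta$ and $\eta$, and constants may depend on them. We replace the charges by bubbles, whose size is set by a parameter $\eps\to0$.

Fix $r_0>0$ such that the balls $B_{6r_0}(y)$, $y\in Y$, are disjoint and do not meet $\cC\cup B_{4\rho}\cup\{|x|\geq1/(4\rho)\}$ for any parameter in $\mathcal P$. Let $\chi_y\in C_c^\infty(B_{2r_0}(y))$ be translates of a radial cutoff, equal to $1$ in $B_{r_0}(y)$, and let $\chi_0=1-\sum_y\chi_y$. Set
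\[U_y=\lambda_y^{-\gamma}U\Bigl(\frac{x-y}{\lambda_y}\Bigr),\qquad U(0)\lambda_y^\gamma=\eps|a_y|,\qquad\varsigma_y={\rm sign}\,a_y.\]
A function on $S^n$ with index $y$ is regarded as a function on $\R^n$ through the stereographic projection of $(x-y)/\lambda_y$. For the index $0$ we use that of $x$.

With this convention $I(U_y^p\phi_y)=U_yJ\phi_y$, where $J$ is the operator on $S^n$ with kernel $c|\xi-\xi'|^{-\beta}$ and $J1=1$. Its eigenvalue on spherical harmonics of degree $j$ is $\prod_{i=0}^{j-1}\frac{\gamma+i}{n-\gamma+i}$; see \cite{DPS}. So the kernel of $1-pJ$ is the space $\mathcal H$ of harmonics of degree one. Fix a finite $m>\max(2,n/(2s))$. Then $J:L^m(S^n)\to C(S^n)$ is compact, and $1-pJ$ is invertible on $L^m(S^n)\cap\mathcal H^\perp$.

For $\phi_0\in L^m(S^n)$ and $\phi_y\in L^m(S^n)\cap\mathcal H^\perp$, we put
\begin{gather*}
v_0=\eps UJ\phi_0,\qquad v_y=\varsigma_yU_y(1+J\phi_y),\\
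v=v_0+\sum_yv_y\in\dot H^s,\qquad u=v+Z(v)\in\cK.
\end{gather*}

\begin{lem}\label{LS}
For small $\eps$ there are $\phi_0$, $\phi_y$ and $\ell_y\in\mathcal H$ such that
\begin{equation}\label{sys}
Lv_0=\chi_0f(u),\qquad Lv_y=\chi_yf(u)-U_y^p\ell_y.
\end{equation}
They are continuous on $\mathcal P$, equivariant under $G$, and tend to zero uniformly as $\eps\to0$.
\end{lem}

\begin{proof}
Let $\phi=(\phi_0,(\phi_y))$ range over the unit ball. Outside $B_{r_0}(y)$ we have $U_y\leq C\eps U$. By Lemma \ref{comp}, $|Z(v)|\leq C\eps U$. Hence $|u|\leq C\eps U$ on ${\rm supp}\,\chi_0$, and $|u-v_y|\leq C\eps$ on ${\rm supp}\,\chi_y$. The same bounds hold for the Lipschitz constants of these quantities with respect to $\phi$. System \eqref{sys} reads
\[\phi_0=\frac{\chi_0f(u)}{\eps U^p},\qquad(1-pJ)\phi_y=\mathcal N_y(\phi)-\varsigma_y\ell_y,\]
where
\[\mathcal N_y(\phi)=\chi_y\,f\Bigl(1+J\phi_y+\varsigma_y\frac{u-v_y}{U_y}\Bigr)-1-pJ\phi_y.\]
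We let $\varsigma_y\ell_y$ be the orthogonal projection of $\mathcal N_y(\phi)$ onto $\mathcal H$.

The right hand side of the first equation and its Lipschitz constant are $O(\eps^{p-1})$. On the sphere, $1-\chi_y$ and $\eps U_y^{-1}1_{{\rm supp}\,\chi_y}$ are bounded and tend to zero a.e. Since $f\in C^1$ and $f'(1)=p$, it follows that $\mathcal N_y(0)\to0$ in $L^m$. It also follows that the Lipschitz constant of $\mathcal N_y$ on a ball around $0$ is arbitrarily small if the radius and $\eps$ are small. The contraction principle gives the solution, and uniqueness gives its equivariance. For fixed $\phi$ the map is continuous on $\mathcal P$, by Lemma \ref{comp} (c) and dominated convergence. So the fixed point is continuous too.
\end{proof}

Let $\mathcal M=\sum_yU_y^p\ell_y$. Since $u$ is the projection of $v$ onto $\cK$,
\begin{equation}\label{VI}
(u,w-u)\geq\int\bigl(f(u)-\mathcal M\bigr)(w-u)\qquad\text{for all }w\in\cK.
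\end{equation}
Note also that $|u|\leq C\sum_yU_y$. In particular, $u$ is bounded.

\begin{lem}\label{est}
Let $\eps$ be small.
\begin{itemize}
\item[(a)] $u\in C^1(B_{6r_0}(y))$, and $u/\eps$ is bounded in $C^1_{\rm loc}(B_{6r_0}(y)\setminus\{y\})$. As $\eps\to0$, $\chi_yf(u)/\eps$ is bounded in $L^1$ and tends to the point mass $a_y$ at $y$. Moreover $(u-v_y)/\eps-R_y\to0$ in $C^1(B_{2r_0}(y))$.
\item[(b)] The conclusions of Proposition \ref{shape} (a) and (c) hold for $u/\eps$. For small $|\tau|$, we have $T_\tau u\in\cK$ and $|T_\tau u-u|\leq C_\eps|\tau|U$.
\end{itemize}
\end{lem}

\begin{proof}
In $B_{6r_0}(y)$ we have $Lu=f(u)-\mathcal M$, and $|u|/\eps\leq C\sum_{y'}\Phi_{y'}$ in $\R^n$. Iterating the interior H\"older estimates \cite[Section 2]{S} gives the first two claims of (a). The claim on $\chi_yf(u)$ follows from $\int U_y^p=\eps|a_y|$ and dominated convergence.

Take cutoffs $\tilde\chi_y\in C_c^\infty(B_{4r_0}(y))$, equal to $1$ in $B_{3r_0}(y)$. Outside the balls $B_{4r_0}(y)$ we have $v/\eps=V+E$, where
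\[E=\frac{v_0}\eps+E_1,\qquad E_1=\sum_y(1-\tilde\chi_y)\Bigl(\frac{v_y}\eps-a_y\Phi_y\Bigr).\]
In particular $Z(v)=\eps Z(V+E)$. Since $v_y=I(\chi_yf(u))-U_y\ell_y/p$, both $E_1$ and $E_1^*$ tend to zero in $C^\infty_{\rm loc}(\R^n)$. So $LE_1/U^p\to0$ in $C^1(S^n)$, and $|LE|\leq o(1)U^p$. Hence Proposition \ref{shape} (a) and (b) apply, and $T_\tau u\in\cK$ for small $|\tau|$.

By Lemma \ref{comp}, $|Z(V+E)-Z(V)|\leq o(1)U$, and this difference is harmonic in $B_{6r_0}(y)$. Also $v_0/\eps\to0$ in $C^1(B_{2r_0}(y))$, because $\chi_0f(u)$ is $O(\eps^p)$ in $C^1(B_{3r_0}(y))$ and $O(\eps^pU^p)$ everywhere. This completes (a).

Now let $\alpha_\tau$ be the supremum of $|T_\tau u-u|/(\eps U)$ outside the balls $B_{r_0/2}(y)$, and let $\alpha'_\tau=\sup|L(T_\tau E-E)|/U^p$. Both are finite. We use (a) inside the balls $B_{5r_0}(y)$ and Proposition \ref{shape} (b) outside them, and obtain $\alpha_\tau\leq C(|\tau|+\alpha'_\tau)$. On the other hand, $LT_\tau v_0=\chi_0(e^\tau x)f(T_\tau u)$ gives $\alpha'_\tau\leq o(1)(|\tau|+\alpha_\tau)$. Hence $\alpha_\tau\leq C|\tau|$ and $\alpha'_\tau\leq o(1)|\tau|$, so Proposition \ref{shape} (c) applies. The last bound in (b) follows, since $u$ is $C^1$ near $Y$.
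\end{proof}

We next remove the multipliers $\ell_y$. We compute them through local Pohozaev identities, an idea used in \cite{PWY}.

\begin{lem}\label{zero}
For small $\eps$ there is a point of $\mathcal P$ at which all the apertures are positive and $\mathcal M=0$.
\end{lem}

\begin{proof}
Let $D_y=(x-y)\cdot\nabla+\gamma$. For $X$ in the span of $D_y,\partial_1,\dots,\partial_n$, define
\[\Lambda_y(X)=-\frac1{\eps^2a_y^2}\int U_y^p\ell_y\,Xv_y.\]
This is continuous on $\mathcal P$, as one sees by integrating by parts. The operator $X$ generates isometries of $\dot H^s$, and $v_y$ is $C^1$ with $|Xv_y|\leq C_\eps U$. So $\int Lv_y\,Xv_y=0$. Since $\gamma uf(u)=nF(u)$, the function $f(u)Xu$ is the divergence of $F(u)$ times a smooth vector field. Thus $\int\chi_yf(u)Xu=O(\eps^{p+1})$. By \eqref{sys} and Lemma \ref{est} (a),
\begin{equation}\label{Lam}
\Lambda_y(X)=\frac1{\eps^2a_y^2}\int\chi_yf(u)\,X(u-v_y)+O(\eps^{p-1})=\frac{XR_y(y)}{a_y}+o(1).
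\end{equation}

Consider the vector field $\mathcal F$ on $\mathcal P$ whose components along $t_l$, $\xi_{l,k}$, $q_1$ and $q_3$ are, respectively,
\[\Lambda_{y_l}(D_{y_l}),\qquad\Lambda_{y_l}(\zeta_{l,k}\cdot\nabla),\qquad\Lambda_{y_3}(D),\qquad-\Lambda_{y_1}(D).\]
Apply Brouwer's theorem to the projection of $z+\mathcal F(z)$ onto $\mathcal P$. It gives $z\in\mathcal P$ with $\mathcal F(z)\cdot(z'-z)\leq0$ for all $z'\in\mathcal P$.

By \eqref{Lam} and Proposition \ref{signs} (a) and (c), the components along $t_l$, $q_1$ and $q_3$ point strictly inward at the ends of their intervals. So they vanish at $z$, and $t_l>0$. In particular $R_{y_l}(y_l)=o(1)$, and Proposition \ref{signs} (b) shows that the component along $\xi_{l,k}$ is positive if $\xi_{l,k}=0$. For fixed $l$ these $n$ components add up to zero, and those with $\xi_{l,k}>0$ are equal to the largest one. So none of them is negative. Hence all of them vanish, and all the $\xi_{l,k}$ are positive.

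To conclude, let $X$ be in the span of $D_y$ and the $\lambda_y\partial_j$, with bounded coefficients. Let $w$ be $v_y$ or $u$. Then $\int U_y^p|w-\varsigma_yU_y|\to0$, and integrating by parts we get
\begin{equation}\label{nondeg}
\int U_y^p\ell_y\,Xw=\varsigma_y\int U_y^{p+1}\ell_y\,\frac{XU_y}{U_y}+o(\|\ell_y\|).
\end{equation}
The functions $XU_y/U_y$ span $\mathcal H$, and $U_y^{p+1}dx$ is a fixed multiple of the measure of $S^n$. For $y=y_1$ and $y=y_3$, $\Lambda_y$ vanishes identically, because $D=D_y+y\cdot\nabla$. So $\ell_y=0$ on these two orbits.

One equation is still missing for $y_2$. Take $w=T_\tau u$ in \eqref{VI}, which is allowed for both signs of $\tau$. The left hand side is nonpositive. Since $\int F(T_\tau u)=\int F(u)$, Lemma \ref{est} (b) gives $\int f(u)(T_\tau u-u)=O(\tau^2)$. Hence $\int\mathcal M(T_\tau u-u)\geq-C_\eps\tau^2$, and so $\int\mathcal M\,Du=0$. By symmetry, $\int U_y^p\ell_y\,Du=0$ for $y=y_2$. Now use \eqref{nondeg} with $w=u$ for $X=\lambda_yD$, and with $w=v_y$ for $X=D_y$ and $X=\lambda_y\zeta_{2,k}\cdot\nabla$. It gives $\|\ell_y\|=o(\|\ell_y\|)$, so $\ell_y=0$.
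\end{proof}

It remains to turn the variational inequality into a Dirichlet problem.

\begin{proof}[Proof of Theorem \ref{th2}]
Fix a small $\eps$ and the parameters of Lemma \ref{zero}. The function $u\in\cK$ is bounded, has compact support, and satisfies \eqref{VI} with $\mathcal M=0$. It is positive at $y_1$ and negative at $y_2$. Let $\mu=Lu-f(u)$.

\emph{Step 1. We show that $\mu\in L^1_{\rm loc}(\R^n)$ and that $u$ is continuous.}
Let $0\leq\varphi\in C_c^\infty(\R^n)$, $t>0$, and $\varphi_t=\min(\varphi,u_+/t)$. Then $u-t\varphi_t\in\cK$, so
\[(u_+,\varphi_t)\leq(u,\varphi_t)\leq\int|f(u)|\varphi.\]
The function $\psi=\varphi-\varphi_t=(\varphi-u_+/t)_+$ satisfies $(\varphi-u_+/t,\psi)\geq\|\psi\|^2$. Hence $(u_+,\psi)\leq t\|\varphi\|^2/4$. We add these inequalities, let $t\to0$, and argue in the same way for $u_-$. It follows that
\[\mu_1=|f(u)|-Lu_+\qquad\text{and}\qquad\mu_2=|f(u)|-Lu_-\]
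are nonnegative measures. So $\mu$ is a measure, with $\mu_-\leq\mu_1+C$ and $\mu_+\leq\mu_2+C$. By \eqref{VI} and Lemma \ref{est} (b), $\mu_+$ is supported in $A$, and $\mu_-$ in $\cC\setminus B_{\rho/2}$.

Each $x_0\in A$ lies in a closed ball of fixed radius contained in $\frac34A$, where $u_-=0$. A bounded function in $\dot H^s$ that vanishes on a ball and satisfies $Lu_-\leq C$ is at most a constant times the $s$-th power of the distance to that ball, by the barrier of \cite[Lemma 2.6]{RS-Dir}. Thus $u_-(x)\leq C|x-x_0|^s$. Testing $\mu_2$ with a cutoff at scale $r$ gives $\mu_2(B_r(x_0))\leq Cr^{n-s}$ for $r\leq1$. The same argument applies to $\mu_1$ on $\cC\setminus B_{\rho/2}$, because $u_+=0$ on $\cC$. Therefore
\[|\mu|(B_r(x))\leq Cr^{n-s}\qquad\text{for all }x\in\R^n,\ r\leq1.\]
Since $n-s>\beta$, the potential of $\mu$ restricted to any ball is continuous, and so $u$ is continuous. Since $n-s>n-1$, we have $|\mu|(\partial\cC)=0$. Finally, $\mu_2$ is a locally bounded function in the interior of $\frac34A$, and so is $\mu_1$ in the interior of $\cC$. Hence $\mu$ is a locally bounded function outside $\partial\cC$, and $\mu\in L^1_{\rm loc}(\R^n)$.

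\emph{Step 2. The domain.}
Define
\[\Omega=\R^n\setminus\{x\in A\cup\cC:\ u(x)=0\}.\]
This set is open. By Lemma \ref{est} (b), it is bounded and contains the origin. The same lemma shows that $u/|x|^2$ and $u^*/|x|^2$ are nondecreasing along rays in $B_{3\rho}$.

Let $x\notin\Omega$ and $\lambda>1$. We check that $\lambda x\notin\Omega$. If $x\in\cC$ and $|\lambda x|\geq2\rho$, then $u(\lambda x)=0$ because $u\in\cK$. If $x\in\cC$ and $|\lambda x|<2\rho$, then $0\geq u(\lambda x)\geq\lambda^2u(x)=0$. If $|x|\geq1/(2\rho)$ and $x^*=x/|x|^2$, then $0\leq u^*(x^*/\lambda)\leq\lambda^{-2}u^*(x^*)=0$, so again $u(\lambda x)=0$. Thus $\Omega$ is star-shaped with respect to the origin, and in particular it is connected.

\emph{Step 3. The equation.}
Each point of $\Omega$ has a neighborhood that either avoids $A\cup\cC$, or on which $|u|$ is bounded below by a positive constant. For smooth $\varphi$ supported there, $u\pm t\varphi\in\cK$ if $t$ is small. So $\mu=0$ in $\Omega$.

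Now let $\varphi\in H^s(\R^n)$ be bounded and vanish a.e.\ outside $\Omega$. Mollifying $\varphi$ and using Step 1, we find
\[(u,\varphi)-\int f(u)\varphi=\int\mu\,\varphi\,dx=0.\]
By truncation, the left hand side also vanishes when $\varphi$ is unbounded. Hence a constant multiple of $u$ is a continuous, sign-changing, bounded solution of \eqref{crit}.
\end{proof}

\end{document}
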